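# Critical first-passage percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider first-passage percolation on $\mathbb Z^d$ in which the edges of weight zero are critical. Its growth rate was known only for $d=2$. We prove upper and lower bounds valid for every $d\ge2$ and every weight distribution. The upper bound has the correct order for $d=2$, and the lower bound has the correct order for $d\ge11$, where we also find the exact asymptotics. For Bernoulli weights, the passage time to distance $n$ lies between $c\log\log n$ and $C\log n$, and is asymptotic to $\log_2\log n$ when $d\ge 11$. We also determine exactly when the dynamical planar model has exceptional times. Along the way we show that the critical one-arm probability is at most $C(\log n)^{-c}$ in every dimension.

## 1. Introduction

Let $G$ be an infinite, connected, locally finite, quasi-transitive graph. Give its edges (bond model) or vertices (site model) independent uniform labels $U\in(0,1)$ and weights $\tau=F^{-1}(U)$, where $F$ is a distribution function on $[0,\infty)$. The passage time $T(A,B)$ is the infimum of the total weights of paths from $A$ to $B$. In the site model the first vertex is not counted. Throughout, the model is **critical**:
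$$F(0)=p:=p_c(G)<1 .$$
Elements of weight zero are called *open*, and $K_x$ is the open cluster of $x$. For a vertex $o$, the time to infinity is $\rho=\sup_W T(o,W^c)$, the supremum being over finite sets $W\ni o$.

On $\mathbb Z^d$ we use the bond model. We write $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$, $\Lambda_n(x)=x+\Lambda_n$, $T_n=T(0,\partial\Lambda_n)$ and $\pi(n)=\mathbb P(0\leftrightarrow\partial\Lambda_n)$.

For $s>0$ put $q(s)=p+(1-p)2^{-s}$ and $a(s)=F^{-1}(q(s))$. Write $a_k=a(k)$ and
$$\Sigma(n)=\sum_{1\le k\le\log_2 n}a_k,\qquad \Phi(n)=\sum_{1\le k\le \log_2 n}\frac{a_k}{k}.$$

### Previous results

**Two dimensions.** Chayes, Chayes and Durrett [CCD] proved $\mathbb ET_n\asymp\log n$ for Bernoulli weights. Damron, Lam and Wang [DLW] proved $\mathbb ET_n\asymp\Sigma(n)$ under a moment condition, and showed that $\rho<\infty$ if and only if $\sum a_k<\infty$.

Damron, Hanson, Harper and Lam [DHHL] studied the *dynamical* site model on the triangular lattice, in which each label is resampled at rate one. They showed that if $\sum a_k=\infty$, there are exceptional times $t$ with $\rho_t<\infty$. They also showed that if $\sum k^{7/8}a_k<\infty$, there are no times with $\rho_t=\infty$. Apart from a slight improvement of the exponent $7/8$, the remaining case was left open. All these proofs use planarity.

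**Higher dimensions.** L. Chayes [Ch] proved $T(0,ne_1)=o(n^{\delta})$ for every $\delta>0$. Kesten [Ke, Remark 3] stated that the argument extends to $\exp(C\sqrt{\log n})$. I know of no better upper bound. The survey [ADH] asks whether the growth is logarithmic for $d=3$ and suggests that it may be slower for large $d$. Sharp results exist for branching random walk [Br], and the model has been studied on random graphs [BDH].

For Bernoulli weights, the statement $T_n\to\infty$ is equivalent to $\theta(p_c)=0$. This was proved in all dimensions in 2026, through an inequality conjectured by Kozma and Nitzan [KN, Le, OA, BR, Go]. I know of no stated rate of decay for $\pi(n)$ when $3\le d\le6$. (For the three-dimensional Ising model, see the recent preprint [Is].)

### New results

Below, $O(1)$ denotes an almost surely finite random bound that does not depend on $n$ or $W$.

**Theorem 1.** For every $d\ge2$ there are $c,C>0$ such that, for every critical $F$, almost surely
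$$c\,\Phi(n)-O(1)\le T_n\le C\,\Sigma(n)+O(1).$$
In particular, $\rho<\infty$ if $\sum a_k<\infty$, and $\rho=\infty$ if $\sum a_k/k=\infty$.

The upper bound has the correct order for $d=2$, by [DLW]. The next theorem shows that the lower bound has the correct order in high dimensions. It uses the mean-field estimates
$$\mathbb P(0\leftrightarrow x)\asymp (1+|x|)^{2-d},\qquad \mathbb P(|K_0|\ge n)\asymp n^{-1/2}. \tag{MF}$$
These are theorems for $d\ge11$ [HS, BA, Ha, FH] and are expected for all $d\ge7$.

**Theorem 2.** Let $d\ge 11$, or more generally let $d\ge7$ and assume (MF). Then $\rho<\infty$ almost surely if and only if $\sum a_k/k<\infty$. If the series diverges, then almost surely
$$\frac{T_n}{\Phi(n)}\to\frac1{\ln\gamma},\qquad\text{where }\gamma=2\text{ for }d\ge8,\text{ and }\gamma=\tfrac32\text{ for }d=7 .$$

The upper bound in Theorem 1 needs no Euclidean geometry.

**Theorem 3.** Consider the critical bond or site model on any $G$ as above.

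(a) Almost surely, $T(o,W^c)\le 11\,\Sigma(|W|)+O(1)$ for all finite $W\ni o$. Also $\mathbb E\,T(o,W^c)\le10\,\Sigma(|W|)+C_G\,\mathbb E\tau$.

(b) Suppose that for some $C$ and $\kappa\in(0,1)$,
$$\mathbb P(|K_x|\ge n)\le Cn^{-\kappa}\quad\text{for all }x,n. \tag{H}$$
Then in the dynamical model, almost surely, $\sup_{t\in[0,1]}T_t(o,W^c)\le C_G\,\Sigma(|W|)+O(1)$ for all finite $W\ni o$. In particular, if $\sum a_k<\infty$, then almost surely $\rho_t<\infty$ for all $t\ge 0$.

Condition (H) holds on the square and triangular lattices by the RSW theorem, and on $\mathbb Z^d$ for $d\ge11$. With [DHHL, Theorem 1.1], this closes the gap described above: **on the triangular lattice, exceptional times exist if and only if $\sum a_k=\infty$.**

Point-to-point times are controlled by a general inequality.

**Theorem 4.** Consider independent bond percolation on a connected, locally finite graph, with arbitrary positive edge probabilities. For finite nonempty sets $A,B$, let $N(A,B)$ be the least number of closed edges on a path from $A$ to $B$. Then $N(A,B)$ is stochastically dominated by a Poisson variable of mean $-\ln\mathbb P(A\leftrightarrow B)$.

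Consequently, for critical $F$ on $\mathbb Z^d$ and $|x|\ge2$, we have $\mathbb E\,T(0,x)\le C_d\,\mathbb E\tau\,\log|x|$. If $\tau$ has an exponential moment, then almost surely $T(0,x)\le C\log|x|$ for all large $x$.

The lower bound in Theorem 1 comes from a quantitative form of $\theta(p_c)=0$.

**Theorem 5.** For critical bond percolation on $\mathbb Z^d$, $d\ge2$, there are $c>0$ and an integer $\beta\ge2$ such that
$$\mathbb P(\Lambda_n\leftrightarrow\partial\Lambda_{n^\beta})\le1-c\qquad\text{for all }n\ge2 .$$
Consequently, $\pi(n)\le C(\log n)^{-c'}$ for some $c'>0$.

I do not prove the expected lower bound of order $\Sigma(n)$ for $d=3,4,5$, nor (H) for $3\le d\le10$. Theorems 1, 3(a), 4 and 5 are unconditional.

### Conventions

Constants $c,C$ may change from line to line. We use the Harris and BK inequalities freely, together with two facts about sums.

First, suppose $b_k\ge0$ is nonincreasing and $\sum_{k\le n}x_k\le Z$ for all $n$, where $Z\ge0$. Summation by parts gives
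$$\sum_{k\le n}x_kb_k\le Zb_1. \tag{1}$$

Second, for fixed $r>1$ and $c,C>0$,
$$\sum_{i\ge0:\ r^i\le C\log_2n}a(cr^i)=\frac{\Phi(n)}{\ln r}+O(1). \tag{2}$$
Indeed, $a$ is nonincreasing, so both sides are within $O(1)$ of $(\ln r)^{-1}\int_1^{\log_2n}a(s)\,ds/s$.

## 2. The Poisson bound

*Proof of Theorem 4.* By exhaustion we may assume the graph is finite. Fix $B$, and put $h(A)=\mathbb P(A\leftrightarrow B)$ and $\lambda=-\ln h(A)$. Let $K$ be the union of the clusters meeting $A$, and let $K^+$ be $K$ together with its neighbours. We claim that
$$\mathbb P\big(h(K^+)\ge y\big)\ge h(A)/y\qquad\text{for }h(A)<y\le1. \tag{3}$$

Explore $K$ by revealing, one at a time, the edges that meet the part found so far. Let $M_j$ be the conditional probability of $A\leftrightarrow B$ after $j$ steps. Let $W_j$ consist of $A$ and the endpoints of the first $j$ revealed edges. The set $W_{j+1}$ is known at time $j$, and the last of these sets is $K^+$. The event $A\leftrightarrow B$ implies $W_j\leftrightarrow B$, which does not depend on the revealed edges. Hence $M_j\le h(W_j)$.

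Stop at the first $j$ such that $h(W_{j+1})\ge y$ or the exploration has ended. The stopped martingale is less than $y$, and it vanishes if $h(K^+)<y$. Optional stopping gives (3).

Put $Z=-\ln h(K^+)$ if $K\cap B=\emptyset$, and $Z=-1$ otherwise. Let $\mathcal E$ be exponential with mean one. Put $Z'=\lambda-\mathcal E$ if $\mathcal E\le\lambda$, and $Z'=-1$ otherwise. Both variables equal $-1$ with probability $e^{-\lambda}$, so (3) shows that $Z'$ dominates $Z$.

Define the nondecreasing functions $\psi_k(u)=\mathbb P(\mathrm{Poisson}(u)\ge k)$, with $\psi_k(-1)=0$. Assume inductively that $\mathbb P(N(A',B)\ge k)\le\psi_k(-\ln h(A'))$ for every $A'$. This is trivial for $k=0$. We have $N(A,B)\le1+N(K^+,B)$. Given $K$, the last variable depends only on unrevealed edges. Therefore
$$\mathbb P(N(A,B)\ge k+1)\le\mathbb E\psi_k(Z)\le\int_0^\lambda e^{-t}\psi_k(\lambda-t)\,dt=\psi_{k+1}(\lambda).$$
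This proves the domination.

On $\mathbb Z^d$ at criticality, $\mathbb P(0\leftrightarrow x)\ge|x|^{-C}$ for $|x|\ge2$ (see [Ce, BD]). Choose a path attaining $N(0,x)$ as a function of the set of open edges. Its closed edges then have independent weights, each distributed as $\tau$ given $\tau>0$. So $T(0,x)$ is dominated by a compound Poisson variable of intensity $C\ln|x|$. Taking means gives the first consequence. A Chernoff bound and the Borel–Cantelli lemma give the second. ∎

## 3. A capacity, and the upper bound

It suffices to prove Theorem 3 for the site model. The bond model on $G$ is the site model on its line graph, which is again quasi-transitive. Replacing $W$ by the set of edges meeting it multiplies $|W|$ by at most the maximum degree $\Delta$. This, and the weight of the first edge, affect only the additive terms, since $a_1\le 2\mathbb E\tau/(1-p)$.

### The capacity

For disjoint finite vertex sets $A,D$, let $\mathcal C(A,D)$ be the union of the clusters meeting $A$ when $A$ is declared open and $D$ closed. Let $\mathbb E_q$ refer to site percolation with parameter $q$, and put $\chi_q=\max_x\mathbb E_q|\mathcal C(\{x\},\emptyset)|$.

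By sharpness of the phase transition [AV], $\chi_q<\infty$ for $q<p$. Also $\chi_q\to\infty$ as $q\uparrow p$. Otherwise $\chi_p<\infty$, and for $q$ slightly above $p$ the $p$-clusters composing a $q$-cluster would be dominated by a subcritical branching process.

Since $\mathbb E_q|\mathcal C(A,D)|\le|A|\chi_q$, there is a sequence $q_i\uparrow p$ along which
$$\operatorname{cap}(A,D)=\lim_i\ \mathbb E_{q_i}|\mathcal C(A,D)|\,/\,\chi_{q_i}$$
exists for all pairs $(A,D)$. A related capacity was introduced in high dimensions in [ASS]. Write $A+x$ for $A\cup\{x\}$. The capacity has the following properties.

* **(C1)** It increases with $A$, decreases with $D$, and is at most $|A|$.
* **(C2)** If $x\notin A\cup D$, then $0\le\operatorname{cap}(A+x,D)-\operatorname{cap}(A,D+x)\le1$.
* **(C3)** If moreover $x$ is adjacent to $A$, then $\operatorname{cap}(A,D)=p\operatorname{cap}(A+x,D)+(1-p)\operatorname{cap}(A,D+x)$.
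* **(C4)** If every neighbour of $A$ lies in $A\cup D$, then $\operatorname{cap}(A,D)=0$.
* **(C5)** $\operatorname{cap}(\{x\},\emptyset)$ equals $1$ for some $x$, and is at least $c>0$ for all $x$.

Property (C1) is clear. Property (C2) follows from $\mathcal C(A+x,D)\subset\mathcal C(A,D+x)\cup\mathcal C(\{x\},\emptyset)$. For (C3), condition on the state of $x$. Property (C4) holds because $\chi_{q_i}\to\infty$. For (C5), note that there are finitely many orbits, and that (C3) gives $\operatorname{cap}(\{x\},\emptyset)\ge p\operatorname{cap}(\{y\},\emptyset)$ for adjacent $x,y$.

**Lemma 6.** Suppose that at each step, given the past, a process $X$ moves by $+(1-q)I$ with probability at least $q+\varepsilon$, and by $-qI$ otherwise. Here $I\in[0,1]$ is determined by the past. Then, for $u>0$, the probability that $X$ ever falls to $X_0-u$ or below is at most $e^{-8\varepsilon u}$.

*Proof.* By Hoeffding's lemma, one step multiplies the conditional mean of $e^{-8\varepsilon X}$ by at most $\exp(-8\varepsilon^2I+8\varepsilon^2I^2)\le1$. Apply the maximal inequality to this supermartingale. ∎

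### Stages and rounds

A *stage* has parameters $L\ge1$ and $s\ge1$. It starts from a pair $(A,D)$ with $\operatorname{cap}(A,D)\ge L$ and with all labels outside $A\cup D$ unexamined. It uses a third set $S$, initially empty.

At each step choose, by a fixed rule, a vertex $x\notin A\cup S\cup D$ adjacent to $A$. Call one of its neighbours in $A$ its *parent*. Find out only which of the intervals
$$(0,p],\qquad (p,q(s)],\qquad (q(s),1)$$
contains $U_x$, and add $x$ to $A$, $S$ or $D$ respectively. When no such $x$ exists, the current *round* ends. We then move $S$ into $A$ and begin a new round.

Put $X=\operatorname{cap}(A\cup S,D)$. The stage ends in *success* as soon as $X\ge4L$, and in *failure* as soon as $X\le L/2$. In either case we then move $S$ into $A$. A round that never ends counts as the last round, and not as a failure.

A vertex has no children while it lies in $S$. Hence **each round adds at most $a(s)$ to the weight of any ancestral line in $A$.**

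**Lemma 7.** A stage fails with probability at most $\exp(-4(1-p)2^{-s}L)$. Given the past, each round is the last of its stage with probability at least $1/10$.

*Proof.* By (C2) and (C3), Lemma 6 applies to $X$ with $q=p$ and $\varepsilon=(1-p)2^{-s}$. This gives the first claim.

For the second, consider $Y=\operatorname{cap}(A,D\cup S)$ during one round. It is a martingale by (C3). It starts at $X>L/2$, and $0\le Y\le X\le4L+1\le5L$ throughout. If the round is not the last, then $Y$ ends at $0$ by (C4). Optional stopping gives $L/2\le5L\,\mathbb P(\text{last})$. ∎

### Proof of Theorem 3(a)

By (C5), there is a finite connected set $A_0\ni o$ with $\operatorname{cap}(A_0,\emptyset)\ge1$. Start from $(A_0,\emptyset)$. At *level* $k=1,2,\dots$, run a stage with $L=4^{k-1}$ and $s=k$. After a success, pass to level $k+1$. After a failure, replace $(A,D)$ by $(A\cup D,\emptyset)$ and repeat level $k$. By (C1), this restores the capacity to at least $L$. Call the vertices moved in this way *rescued*.

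After success at level $k$ we have $|A|\ge4^k$. So $A$ contains a vertex outside $W$ by the end of level $J=\lfloor\log_4|W|\rfloor+1$. It also does so if a round at some level up to $J$ never ends. The ancestral line of that vertex starts in $A_0$. Its weight is at most $a_k$ for each round at a level $k\le J$, plus the weight of at most one rescued vertex for each failure.

An attempt at level $k$ fails with probability at most $f_k=\exp(-(1-p)2^k)$. The total number of failures therefore has mean at most $\sum_k f_k/(1-f_k)<\infty$. Thus $A_0$, the rescued vertices and the repeated attempts together contribute $O(1)$.

Let $N_k$ be the number of rounds in the first attempt at level $k$. By Lemma 7, these variables are dominated by independent geometric variables of mean $10$. Hence $\sum_{k\le n}N_k\le11n+O(1)$ almost surely. Applying (1) with $x_k=N_k-11$ gives the almost sure bound.

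For the mean, stop when $A$ first contains a vertex outside $W$. Given the history, a rescued vertex has a label uniform on an interval of length at least $(1-p)/2$. Its mean weight is therefore at most $2\mathbb E\tau/(1-p)$. The mean number of rounds at level $k$ is at most $10/(1-f_k)$. Summing gives $10\Sigma(|W|)+C\,\mathbb E\tau$. ∎

Taking $W=\Lambda_{n-1}$ proves the upper bound in Theorem 1, since $\Sigma(|\Lambda_n|)\le d\,\Sigma(n)+O(1)$.

## 4. No exceptional times

To treat all times at once, we need the exploration to fail with a probability that is small compared with the reciprocal of the number of labels it reads. We therefore relate capacity to volume.

**Lemma 8.** Under (H), $\operatorname{cap}(A,\emptyset)\ge c|A|^{\kappa/2}$ for every finite $A$.

*Proof.* By (H), $\sum_{y\in A}\mathbb P(x\leftrightarrow y)\le C|A|^{1-\kappa}$. Averaging over subsets of size $\lceil c|A|^{\kappa/2}\rceil$, we find a subset $Q\subset A$ of this size for which the event
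$$\mathcal B=\{\text{two distinct points of }Q\text{ are connected}\}$$
has probability at most $1/2$.

Work at a parameter $q<p$, and put $Z_z=|K_z\cap Q|$. If $Z_z\ge2$, take a spanning tree of $K_z$ rooted at $z$. Choose a vertex furthest from $z$ whose subtree contains at least two points of $Q$. That subtree contains at most $\Delta+1$ points of $Q$. Every other point of $K_z\cap Q$ is joined to $z$ outside it. Hence
$$Z_z\le(\Delta+1)\mathbf 1_{\{Z_z\ge1\}}+\sum_{x\in Q}\mathbf 1_{\{x\leftrightarrow z\}\circ\mathcal B}.$$
Taking expectations, using BK and summing over $z$, we get
$$\tfrac12\sum_{x\in Q}\mathbb E_q|K_x|\le(\Delta+1)\,\mathbb E_q|\mathcal C(Q,\emptyset)|.$$
Since $\mathbb E_q|K_x|=q\,\mathbb E_q|\mathcal C(\{x\},\emptyset)|$, property (C5) gives $\operatorname{cap}(Q,\emptyset)\ge c|Q|$. ∎

*Proof of Theorem 3(b).* Put $\sigma=\kappa/4$, fix an integer $b\ge1/\sigma$, and set
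$$n_i=2^{b^i},\qquad s_i=\sigma b^i/2,\qquad \eta_i=2^{-s_i}=n_i^{-\sigma/2}.$$
We explore in *epochs* $i=i_0,i_0+1,\dots$, where $i_0$ is large. Epoch $i$ starts with
$$|A\cup D|=n_i,\qquad \operatorname{cap}(A,D)\ge n_i^{\sigma}. \tag{4}$$
By Lemma 8, we may begin with $D=\emptyset$ and any connected set $A_0\ni o$ of size $n_{i_0}$.

**First part of an epoch.** Run successive stages with $s=s_i$ and $L=n_i^\sigma,4n_i^\sigma,\dots$. Interrupt them as soon as $|A\cup S\cup D|=n_{i+1}$, and move $S$ into $A$. By (C1), at most $b^{i+1}$ stages are begun. *Abort* if a stage fails, or if more than $C_1b^{i+1}$ rounds are begun. For a large absolute constant $C_1$, Lemma 7 and a binomial tail bound show that this has probability at most
$$b^{i+1}\exp\big(-4(1-p)n_i^{\sigma/2}\big)+n_{i+1}^{-2}.$$

**Second part.** Let $D'$ be the set of vertices added to $D$ in this epoch. Given the history, their labels are independent and uniform on $(q(s_i),1)$. Move to $A$ the set $\xi$ of those with label at most $q(s_i-1)$. Each is moved with probability at least $\eta_i$. The resulting capacity is $g(\xi)=\operatorname{cap}(A\cup\xi,D\setminus\xi)$. Abort if $g(\xi)<n_{i+1}^\sigma$. Otherwise (4) holds for $i+1$.

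By Lemma 8 and (C2),
$$g(D')\ge cn_{i+1}^{2\sigma}-n_i\ge c'n_{i+1}^{2\sigma}.$$
Reveal $\xi$ one vertex at a time. Let $X$ be the conditional mean of $g$, computed as if each undecided vertex were included independently with probability $\eta_i/2$. We have
$$\mathcal C(A\cup\xi,D\setminus\xi)=\bigcup_{x\in A\cup\xi}\mathcal C\big(\{x\},(A\cup D)\setminus\{x\}\big),$$
and the individual sets on the right do not depend on $\xi$. Hence $X_0\ge\eta_i\,g(D')/2$. By (C2), Lemma 6 applies with $q=\varepsilon=\eta_i/2$. For large $i$ it shows that $g(\xi)\ge X_0/2\ge n_{i+1}^\sigma$, except with probability at most $\exp(-n_{i+1}^\sigma)$.

**All times.** Let $\mathcal B_i$ be the event that the procedure aborts in epoch $i$. For $i_0$ large we have shown that $\mathbb P(\mathcal B_i)\le2n_{i+1}^{-2}$. This event is decided by reading at most $n_{i+1}$ labels, all within a fixed finite set.

Suppose $\mathcal B_i$ holds at some time in $[0,1]$ but not at time $1$. Then, at some moment when $\mathcal B_i$ holds, one of the labels being read is resampled. By stationarity, the expected number of such resamplings is at most $n_{i+1}\mathbb P(\mathcal B_i)$. Hence
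$$\mathbb P(\mathcal B_i\text{ holds at some }t\in[0,1])\le(1+n_{i+1})\,\mathbb P(\mathcal B_i)\le4/n_{i+1}.$$
So, with probability tending to one as $i_0\to\infty$, the procedure never aborts at any $t\in[0,1]$.

On that event, epoch $i$ adds at most
$$(C_1b^{i+1}+1)\,a(s_i-1)\le C\sum_{s_{i-1}<k\le s_i-1}a_k$$
to the weight of any ancestral line. It ends with $|A|\ge n_{i+1}^\sigma$. Take the least $i\ge i_0$ with $n_{i+1}^\sigma>|W|$. Then either $i=i_0$ or $s_i\le\log_2|W|$. The weights in $A_0$ are almost surely bounded over $t\in[0,1]$. Summing over epochs proves the theorem. ∎

## 5. Annulus crossings and the lower bound

Theorem 5 follows from RSW when $d=2$, so assume $d\ge3$. We use four known results.

* **Gluing** (see [OA, Proposition 2.1] and [Go, Theorem 1]; this form is in [Pe, §2]). For independent bond percolation on a finite graph with edge probabilities in $[0,1]$, a vertex $o$ and vertex sets $A,B$,
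$$\mathbb P(o\leftrightarrow A,\ o\nleftrightarrow B)\le\max_{x\in A}\mathbb P(x\nleftrightarrow B).$$
* **Local uniqueness** ([Ce]; see [DKT, Proposition 1]). There is $\alpha\in(0,1)$ with the following property. For large $m$, the probability that two distinct clusters of the configuration restricted to $\Lambda_m$ join $\Lambda_{m^\alpha}$ to $\partial\Lambda_m$ is at most $m^{-\alpha}$.
* **Finner's inequality** [Fi]. On a finite product space, let $f_j\ge0$ depend only on the coordinates in $S_j$. Let $\lambda_j\ge0$ satisfy $\sum_{j:\,e\in S_j}\lambda_j\le1$ for each coordinate $e$. Then $\mathbb E\prod_j f_j^{\lambda_j}\le\prod_j(\mathbb Ef_j)^{\lambda_j}$.
* **Half-spaces** [BGN]. At $p_c$ there is no infinite cluster in a half-space.

The renormalisation in §5.2 follows [GM, KN, OA, Pe]. Those arguments use fully open seed boxes, which are exponentially rare. The new ingredient is Lemma 9, which needs no seeds and works at polynomial scales.

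Fix a small $\delta=\delta(d)>0$, let $n$ be large, and put
$$m=n^{\lceil(d+1)/\alpha\rceil},\qquad w=m^{3d+6},\qquad \ell=(d+20)w .$$
We will derive a contradiction from the assumption
$$\mathbb P(\Lambda_n\nleftrightarrow\partial\Lambda_\ell)\le\delta^{d2^d}. \tag{5}$$
This proves the first claim of Theorem 5 for large $n$. For each of the remaining $n$, the crossing probability is less than one.

The *facets* of $\Lambda_r$ are the $d2^d$ sets
$$\{x\in\Lambda_r:\ \epsilon_ix_i=r,\ \epsilon_jx_j\ge0\text{ for all }j\},\qquad i\le d,\ \epsilon\in\{\pm1\}^d .$$
By (5), symmetry and Harris's inequality, $\Lambda_n$ is joined within $\Lambda_\ell$ to any given facet of $\Lambda_\ell$ with probability at least $1-\delta$. A union bound also gives
$$\pi(r)\ge\frac1{2|\Lambda_n|}\ge\frac1m\qquad\text{for } r\le\ell/2. \tag{6}$$

### 5.1 Extension at polynomial scales

Write $B^{+r}$ for the $\ell^\infty$-neighbourhood of radius $r$ of a set $B$.

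**Lemma 9.** Assume (5). Let $\mathbf P$ be a product measure on a finite subgraph of $\mathbb Z^d$. Let $B$ be a rectangle with half-widths at most $3\ell$, let $B'$ be a vertex set, and let $o\notin B^{+2w}$. Suppose that:

1. every edge of $B^{+2w}$ has parameter $p$;
2. for each $x\in B^{+w}$, every edge of $\Lambda_\ell(x)$ has parameter at least $p$, and some facet of $\Lambda_\ell(x)$ lies in $B'$.

Then, for $n$ large, $\mathbf P(o\leftrightarrow B,\ o\nleftrightarrow B')\le20\delta^{1/4}$.

*Proof.* **Step 1: relays.** Let $\omega$ be the configuration. Call $x\in B^{+w}$ a *relay* if
$$\mathbf P\big(x\nleftrightarrow B'\mid\omega|_{\Lambda_m(x)}\big)\le4\delta .$$
This is an increasing event of the edges of $\Lambda_m(x)$.

Let $\mathcal A=\{x\leftrightarrow\partial\Lambda_m(x)\}$. Suppose that $\mathcal A$ holds, that $\Lambda_n(x)$ is joined to the facet in hypothesis 2, and that only one cluster of $\Lambda_m(x)$ joins $\Lambda_n(x)$ to $\partial\Lambda_m(x)$. Then $x\leftrightarrow B'$. Harris's inequality, local uniqueness and (6) therefore give
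$$\mathbf P(\mathcal A,\ x\nleftrightarrow B')\le\delta\pi(m)+n^{-d-1}\le2\delta\pi(m).$$
By Markov's inequality, $x$ is a relay with probability at least $\pi(m)/2\ge1/(2m)$.

**Step 2: a cluster that reaches $B$ contains many relays.** Let $f$ be the Euclidean distance to the convex hull of $B$. Put
$$r=d^2m,\qquad t_j=w-4drj,\qquad J=\lfloor w/(8dr)\rfloor .$$
Let $\mathcal F_j$ be generated by the edges having an endpoint with $f>t_j$.

For $1\le j\le J$, let $H_j\in\mathcal F_j$ be the event that $o$ is joined to some $y$ with $f(y)\le t_j$ by an open path whose other vertices have $f>t_j$. The event $o\leftrightarrow B$ implies every $H_j$. On $H_j$, choose such a $y$ in an $\mathcal F_j$-measurable way. Note that $f(y)>t_j-1\ge w/2-1$.

Let $\nu$ be the unit vector from $y$ towards the nearest point of the convex hull, and put
$$V=\{y\}\cup\{y+z:\ z\in\Lambda_{3r},\ \nu\cdot z\ge1/d\}.$$
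We have $f(y+z)^2\le f(y)^2-2f(y)\,\nu\cdot z+|z|^2$, and $w/r^2$ is large. Since $f$ is also 1-Lipschitz, every vertex of $V$ satisfies $t_{j+1}<f\le t_j$. So the edges inside $V$ are unexamined given $\mathcal F_j$, and are determined by $\mathcal F_{j+1}$.

We claim there is an $x$, determined by $y$, such that $\Lambda_m(x)\subset V$ and
$$\mathbb P(y\leftrightarrow x\text{ in }V)\ge p\,\pi(r)/|\Lambda_r|^2 .$$
Choose a facet of $\Lambda_r$ on which $\nu\cdot z\ge r/d$. By symmetry it contains a point $z$ with $\mathbb P(0\leftrightarrow z\text{ in }\Lambda_r)\ge\pi(r)/|\Lambda_r|$. On a connecting path, consider the vertex with the least scalar product with $\nu$. A union bound yields a deterministic $u\in\Lambda_r$ with $\nu\cdot u\le0$ such that
$$\mathbb P\big(u\leftrightarrow z\text{ in }\{v\in\Lambda_r:\nu\cdot v\ge\nu\cdot u\}\big)\ge\pi(r)/|\Lambda_r|^2 .$$
Take a unit lattice vector $e$ with $\nu\cdot e\ge1/d$. Translate $u$ to $y+e$, and require the edge $\{y,y+e\}$ to be open. The point $x=y+e+z-u$ satisfies $\nu\cdot(x-y)\ge 1/d+dm$, so $\Lambda_m(x)\subset V$. This proves the claim.

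By Harris's inequality, Step 1 and (6), on $H_j$ the conditional probability that $y\leftrightarrow x$ in $V$ and that $x$ is a relay is at least $m^{-2d-3}$. Different values of $j$ produce different relays. Count trial $j$ as a success if it produces a relay or if $H_j$ fails. The number of successes dominates a binomial variable of mean $Jm^{-2d-3}\ge cm^{d+2}$.

Put $\zeta=1/(m|\Lambda_m|)$ and $k=\lceil\delta^{-1/4}/\zeta\rceil$, so that $k\le Cm^{d+1}$. For large $n$,
$$\mathbf P(o\leftrightarrow B,\ K_o\text{ contains fewer than }k\text{ relays})\le\delta. \tag{7}$$

**Step 3: conditioning on a sparse set.** The gluing inequality requires conditioning on many relay boxes at once, and this could spoil the relays. We show that it rarely does if the boxes are sparse.

Mark each vertex of $B^{+w}$ with probability $\zeta$, independently of the others and of $\omega$. Let $\xi$ be the marked set. For a vertex set $Q$, let $S(Q)$ be the union of the edge sets of the boxes $\Lambda_m(x)$, $x\in Q$. Each edge lies in $S(\xi)$ with probability at most $1/m$. Define
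$$g_Q(x)=\mathbf P\big(x\nleftrightarrow B'\mid\omega|_{S(Q\cup\{x\})}\big),\qquad \bar g(x)=\sum_Q\mathbb P(\xi=Q)\,g_Q(x).$$

Condition on a configuration in $\Lambda_m(x)$ that makes $x$ a relay. Each $g_Q(x)$ then lies in $[0,1]$, has mean at most $4\delta$, and depends only on edges in $S(Q)$. Using Finner's inequality with weights $m\,\mathbb P(\xi=Q)$, and $e^g\le1+(e-1)g$, we get
$$\mathbf E\,e^{m\bar g(x)}\le\prod_Q\big(\mathbf E\,e^{g_Q(x)}\big)^{m\mathbb P(\xi=Q)}\le e^{7\delta m}.$$
Markov's inequality and a union bound give
$$\mathbf P\big(\text{some relay }x\text{ has }\bar g(x)>8\delta\big)\le(9\ell)^de^{-\delta m}\le\delta. \tag{8}$$

Let $A=\{x\in\xi:\ g_\xi(x)\le\sqrt\delta\}$. Given $\xi$ and $\omega|_{S(\xi)}$, this set is deterministic and the configuration has a product law. By gluing, the event $\{o\leftrightarrow A,\ o\nleftrightarrow B'\}$ has probability at most $\sqrt\delta$.

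Now fix $\omega$ such that $K_o$ contains $k$ relays, each with $\bar g\le8\delta$. The probability that none of them is marked is at most $e^{-k\zeta}\le\delta^{1/4}$. The value $g_\xi(x)$ does not depend on whether $x$ is marked. So the probability that one of them is marked but not in $A$ is at most $k\zeta\cdot8\sqrt\delta\le16\delta^{1/4}$. Outside these two events, $o\leftrightarrow A$.

Together with (7) and (8), the total is at most $2\delta+\sqrt\delta+17\delta^{1/4}\le20\delta^{1/4}$. ∎

### 5.2 Proof of Theorem 5

For $v\in\mathbb Z^2\times\{0\}^{d-2}$, put
$$Q_v=10\ell v+[-5\ell,5\ell)^d,\qquad M_v=\Lambda_{2\ell}(10\ell v).$$
Let $E_v$ be the set of edges $\{x,x+e_i\}$ with $x\in Q_v$. These sets are disjoint. Put $o=3\ell e_3$, and let $\mathbb P^*$ be critical percolation conditioned on all edges of $\Lambda_n(o)$ being open.

Let $u,v$ be adjacent. We claim that any product measure on a finite subgraph that agrees with $\mathbb P^*$ on $E_u\cup E_v$ satisfies
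$$\mathbf P(o\leftrightarrow M_v,\ o\nleftrightarrow M_u)\le\delta_1:=20(d+10)\delta^{1/4}. \tag{9}$$

To see this, form a chain of rectangles starting from $M_v$. In each of the first ten steps, increase all half-widths by $w$ and translate by $\ell(u-v)$. In step $10+i$, for $i=1,\dots,d$, increase all half-widths by $w$ and then decrease the $i$th by $\ell$. The half-widths remain in $[\ell,3\ell-10w]$, and the last rectangle lies in $M_u$.

Lemma 9 applies to each consecutive pair $B,B'$. Indeed, $B^{+2w}$ misses $\Lambda_n(o)$, and $B^{+(w+\ell)}\subset Q_u\cup Q_v$. In a translation step, use a facet in the direction $u-v$. In step $10+i$, use the direction $\pm e_i$ that points towards the centre of $B$. In both cases let the other signs point towards the centre. Summing over the $d+10$ steps gives (9).

Now examine the sites $v$ one at a time under $\mathbb P^*$, revealing $E_v$ when $v$ is examined. Let $E$ be the set of edges revealed so far. Call an unexamined site $v$ *ready* if
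$$\mathbb P^*\big(o\leftrightarrow M_v\text{ using }E\cup E_v\ \big|\ \omega|_E\big)\ge1-\sqrt{\delta_1}.$$
A ready site remains ready when other sites are examined, since they only add available edges. Initially $0$ is ready, because $\Lambda_\ell(o)\subset Q_0$ has a facet in $M_0$.

After examining a ready site $v$, call it *good* if $o\leftrightarrow M_v$ through revealed edges and all its unexamined neighbours are now ready. For each such neighbour $u$, apply (9) on $E\cup E_v\cup E_u$ with the previously revealed edges frozen. Markov's inequality shows that, given the past, $v$ is good with probability at least $1-5\sqrt{\delta_1}$.

Start at $0$, and keep examining unexamined neighbours of good sites. The set of good sites dominates the cluster of the origin in site percolation on $\mathbb Z^2$ with parameter $1-5\sqrt{\delta_1}$. If $\delta$ is small, it is infinite with positive probability. Then $o$ lies in an infinite cluster inside a slab. Since $\mathbb P^*$ is absolutely continuous with respect to $\mathbb P$, this contradicts [BGN]. Thus (5) is false, and the first claim is proved.

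Put $n_i=2^{\beta^i}$. The events $\Lambda_{n_i}\leftrightarrow\partial\Lambda_{n_{i+1}}$ depend on disjoint edge sets. Hence $\pi(n_i)\le(1-c)^i$, which gives the second claim. ∎

### 5.3 The lower bound in Theorem 1

Put $s_i=(d+1)\beta^{i+1}$. Let $G_i$ be the event that no path of edges with labels at most $q(s_i)$ joins $\Lambda_{n_i}$ to $\partial\Lambda_{n_{i+1}}$. These events are independent. The probability that some edge of $\Lambda_{n_{i+1}}$ has a label in $(p,q(s_i)]$ is at most $C/n_{i+1}$. Hence $\mathbb P(G_i)\ge c/2$ for large $i$.

Crossing the $i$th annulus costs at least $a(s_i)\mathbf 1_{G_i}$. The strong law of large numbers, (1) and (2) give
$$T_n\ge\frac c3\sum_{i:\,n_{i+1}\le n}a(s_i)-O(1)\ge\frac{c}{3\ln\beta}\,\Phi(n)-O(1).\qquad∎$$

*Remark.* It is expected that $\sup_n\mathbb P(\Lambda_n\leftrightarrow\partial\Lambda_{2n})<1$ for $d\le5$. Under that hypothesis, the same argument with dyadic annuli gives $T_n\ge c\Sigma(n)-O(1)$, matching the upper bound.

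## 6. High dimensions

We now prove Theorem 2. For $d\ge 8$, the answer agrees with Bramson's for branching random walk [Br]. It suffices to show that, almost surely,
$$T_n\ge\frac{\Phi(n)}{\ln r}-O(1)\ \text{ for each } r>\gamma,\qquad T_n\le\frac{\Phi(n)}{\ln r}+O(1)\ \text{ for each } r<\gamma\text{ close to }\gamma .$$

### 6.1 Lower bound

Let $r>\gamma$ and $n_i=2^{r^i}$. Put $H_{i_0}=\{0\}$. Let $H_{i+1}$ be the union of the open clusters meeting $H_i^+$, where $H_i^+$ is $H_i$ together with its neighbours. Given the sets up to $H_i$, the edges that determine $H_{i+1}$ are unexamined.

Define the *size* of $H_i$ to be its cardinality if $d\ge8$, and its $\ell^\infty$-radius if $d=7$. Suppose $H_i$ has size at most $n_i$. We bound the conditional probability that $H_{i+1}$ has size greater than $n_{i+1}$.

For $d\ge8$, apply Markov's inequality to $\sum_{x\in H_i^+}\min(|K_x|,n_{i+1})$ in an independent configuration. By (MF), the bound is $Cn_in_{i+1}^{-1/2}$.

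For $d=7$, we use two consequences of (MF): $\pi(n)\le Cn^{-2}$ [KNa], and the half-space one-arm probability is at most $Cn^{-3}$ [CH, Theorem 1 and the discussion after Theorem 2]. Split a path from $H_i^+$ at its first visit to $\partial\Lambda_{\lceil 3n_i\rceil}$. The splitting point has a half-space arm of length $n_i$ and a disjoint arm of length $n_{i+1}/2$. By BK, the bound is $Cn_i^{6}\,n_i^{-3}\,n_{i+1}^{-2}$.

Both bounds are summable, because $r>\gamma$.

For $i>i_0$, the boundary edges of $H_i$ are closed. Given the set of open edges, their labels are uniform on $(p,1)$. If $H_i$ has size at most $n_i$, then $H_i\subset\Lambda_{n_i}$. In that case all its boundary edges have weight at least $a((d+1)r^i)$, except with probability $C/n_i$.

The edge boundaries of the sets $H_i$ are disjoint. So, with probability tending to one as $i_0\to\infty$,
$$T_n\ge\sum_{i>i_0:\ n_i<n}a\big((d+1)r^i\big)\qquad\text{for all }n.$$
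Now apply (2).

### 6.2 Upper bound

Put $g(x)=\sum_z\mathbb P(0\leftrightarrow z)\mathbb P(z\leftrightarrow x)$. By (MF), $g(x)\le C(1+|x|)^{4-d}$. Call a finite set *$m$-wide* if it contains a nonempty set $Q$ such that
$$\sum_{y\in Q}g(x-y)\le|Q|/m\qquad\text{for all }x\in Q. \tag{10}$$

**Lemma 10.** Fix $\delta\in(0,1/100)$, let $m$ be large, and put $L=m^\delta$. Let $W$ be $m$-wide. Perform critical percolation on the edges not meeting $W$. Independently, declare each boundary edge of $W$ *usable*, independently of the others and with probability at least $1/(2L)$. Let $W'$ consist of $W$ and the clusters of the outer endpoints of the usable edges. Then $W'$ is $m^{\gamma-14\delta}$-wide with probability at least $1-C/L$.

*Proof.* Complete the percolation by sampling the edges that meet $W$ independently of everything else. In this proof, clusters refer to the completed configuration.

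Colour each vertex green independently with probability $1-e^{-h}$, where $h=L^8/m^2$. Write $x\leftrightarrow\mathcal G$ if $K_x$ contains a green vertex. By (MF), $M:=\mathbb P(0\leftrightarrow\mathcal G)\asymp\sqrt h$. By BK,
$$\mathbb P(x\leftrightarrow y,\ x\leftrightarrow\mathcal G)\le Mg(x-y),\qquad \mathbb P(x\leftrightarrow\mathcal G,\ y\leftrightarrow\mathcal G,\ x\nleftrightarrow y)\le M^2. \tag{11}$$

Put $R=h^{-1/4}$ and $\Gamma=\sum_{x\in\Lambda_R}g(x)^2$. Then $\Gamma$ is at most $C$, $C\log R$ or $CR$, according as $d\ge9$, $d=8$ or $d=7$. Call $x$ *regular* if
$$\sum_{y\in K_x\cap\Lambda_R(x)}g(x-y)\le L\Gamma .$$
Call a cluster $K$ *good* if $L^{-2}\le h|K|\le L^2$ and at least half of its vertices are regular.

By (MF),
$$\mathbb P(h|K_0|>L^2)+h\,\mathbb E\big[|K_0|;\ h|K_0|<L^{-2}\big]\le CM/L .$$
By the mass-transport principle, (11) and Markov's inequality,
$$\mathbb P(0\leftrightarrow\mathcal G,\text{ most of }K_0\text{ is irregular})\le2\,\mathbb P(0\leftrightarrow\mathcal G,\ 0\text{ is irregular})\le2M/L .$$
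Hence $\mathbb P(0\leftrightarrow\mathcal G,\ K_0\text{ is not good})\le CM/L$.

Let $Q\subset W$ satisfy (10), and put $\mu=|Q|M$. Let $Z$ count the points $x\in Q$ with $x\leftrightarrow\mathcal G$. Let $Z_2$ count the ordered pairs of such points, not necessarily distinct, that lie in the same cluster. By (10) and (11),
$$\mathbb EZ=\mu,\qquad\operatorname{Var}Z\le\mathbb EZ_2\le M|Q|^2/m\le C\mu^2/L^4 .$$
So, with probability at least $1-C/L$, at least $\mu/4$ of these points lie in good clusters, and $Z_2\le\mu^2/L^3$. By Cauchy–Schwarz, at least $L^3/16$ good clusters then meet $Q$.

Fix such a configuration, and let $K$ be one of these clusters. Each vertex of $K$ belongs to $W'$ with probability at least $1/(2L)$. For a vertex outside $W$, this is seen by following an open path from it until the path first enters $W$. Therefore, with probability at least $1/(4L)$, the set $W'$ contains at least a fraction $1/(4L)$ of the regular vertices of $K$.

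This event depends only on the boundary edges whose outer endpoint is in $K$. These events are thus independent for different clusters, and one of them occurs with probability at least $1-e^{-L^2/64}$.

For that cluster, let $Q'$ be the set of its regular vertices in $W'$. Then $|Q'|\ge1/(8L^3h)$, and for $x\in Q'$,
$$\sum_{y\in Q'}g(x-y)\le L\Gamma+CR^{4-d}L^2/h\le CL^2h^{\gamma/2-1}.$$
So $W'$ is $cL^{-5}h^{-\gamma/2}$-wide. Finally, $cL^{-5}h^{-\gamma/2}\ge c\,m^\gamma L^{-13}\ge m^{\gamma-14\delta}$. ∎

To finish, put
$$r=\gamma-14\delta,\qquad m_i=2^{r^i},\qquad s_i=\delta r^i,\qquad I_i=(q(s_{i+1}),q(s_i)].$$
The intervals $I_i$ are disjoint. For large $i_0$, choose a deterministic $m_{i_0}$-wide set, for instance a large set of widely separated points. Let $W_{i_0}$ be the union of the open clusters meeting it. It is almost surely finite.

Given $W_i$, call a boundary edge usable if its label lies in $I_i$, and let $W_{i+1}=W_i'$ as in Lemma 10. We reveal only which boundary edges are usable, and whether the newly encountered edges are open.

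Given the past, the edges not meeting $W_i$ are unexamined. The boundary edges of $W_i$ have independent labels, each uniform on $(p,1)$ minus some of the earlier intervals. So each is usable with probability at least $2^{-s_i}-2^{-s_{i+1}}\ge1/(2m_i^\delta)$. By Lemma 10, with probability at least $1-C\sum_{i\ge i_0}m_i^{-\delta}$, every $W_i$ is $m_i$-wide. In that case $|W_i|\ge m_i$, since $g(0)\ge1$.

Every vertex of $W_{i+1}$ is within passage time $a(s_i)$ of $W_i$. Also, $W_i$ is not contained in $\Lambda_n$ once $m_i>|\Lambda_n|$. By (2),
$$T_n\le\max_{x\in W_{i_0}}T(0,x)+\sum_{i\ge i_0:\ m_i\le|\Lambda_n|}a(\delta r^i)\le\frac{\Phi(n)}{\ln r}+O(1).$$
Letting $i_0\to\infty$ shows that this holds almost surely. Letting $\delta\to0$ completes the proof of Theorem 2. ∎
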